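\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ze}{\zeta}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Res}[1]{\underset{#1}{\operatorname{Res}}\,}
\newcommand{\matr}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Linear independence of dilogarithm values]{Linear independence of $1$, $\log 2$, $\pi^2$, and the dilogarithm at reciprocals of integers}
\author{Claude}
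\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $1$, $\Li_1(1/m)$, $\Li_2(1/m)$ are linearly independent over $\bQ$ for every integer $m\ne0,1$, with a finite measure of independence. In particular, $1$, $\log2$, $\pi^2$ are linearly independent, and both L\'evy's constant $\pi^2/(12\log 2)$ and $\Li_2(1/2)$ are irrational. For $|m|\ge20$ the number $\Li_3(1/m)$ can be added to the list.

The proof uses Hankel determinants of the kind introduced by Fauzan \cite{F}. Their non-vanishing comes from the Lax equation for a discrete Riemann--Hilbert problem, derived by the method of Borodin and Boyarchenko \cite{BB}.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} Let $\Li_j(z)=\sum_{t\ge1}z^t/t^j$, so that $\Li_1(z)=-\log(1-z)$. Given an integer $m\ne0,1$ and a natural number $s$, we ask whether the numbers
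\begin{equation}\label{list}
1,\quad \Li_1(1/m),\quad\dots,\quad \Li_s(1/m)
\end{equation}
are linearly independent over $\bQ$.

The answer is expected to be positive in all cases. Pad\'e approximation confirms this when $|m|$ is large compared with $s$, see \cite{N}, \cite{Ch}, \cite{H1}. For $s=2$, Hata \cite{H2} proved the independence for $m\le-5$ and $m\ge7$, and Rhin and Viola \cite{RV1} proved that $\Li_2(1/6)$ is irrational; see also \cite{RV2}. These works leave open even the irrationality of $\Li_2(1/m)$ for $m=-4,-3,-2,2,3,4,5$. For $s=3$, the Pad\'e constructions known to us require $|m|$ to be of the order of $10^3$.

The smallest values of $m$ are of particular interest, because
\[
\Li_1(-1)=-\log2,\qquad \Li_2(-1)=-\frac{\pi^2}{12},\qquad
\Li_2(1/2)=\frac{\pi^2}{12}-\frac{\log^22}{2}.
\]
Here the question concerns quadratic relations between the logarithms $\log2$ and $\log(-1)$, to which Baker's theorem on linear forms does not apply.

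\subsection{} Our main result settles the case $s=2$.

\begin{thm}[Linear independence]\label{t:main}
Assume that either $s=2$ and $m$ is any integer other than $0$ and $1$, or $s=3$ and $m$ is an integer with $|m|\ge20$. Then the numbers \eqref{list} are linearly independent over $\bQ$. Moreover, there is $\kappa=\kappa(m,s)$ such that
\begin{equation}\label{measure}
\bigl|c_0+c_1\Li_1(1/m)+\dots+c_s\Li_s(1/m)\bigr|\ge(2H)^{-\kappa}
\end{equation}
for all integers $c_0,\dots,c_s$ with $H=\max(|c_1|,\dots,|c_s|)\ge1$.
\end{thm}

\begin{cor}\label{c:main}
The numbers $1$, $\log2$, $\pi^2$ are linearly independent over $\bQ$. The numbers $\pi^2/(12\log2)$ and $\pi^2-6\log^22$ are irrational, and they are not Liouville numbers.
\end{cor}

The corollary is obtained by taking $m=-1$ and $m=2$. Recall that $\pi^2/(12\log2)$ is L\'evy's constant, the exponential growth rate of the continued fraction denominators of almost every real number. To our knowledge, Corollary \ref{c:main} and the cases $-4\le m\le5$ of Theorem \ref{t:main} are new, as is the range of $m$ for $s=3$.

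Theorem \ref{t:main} follows from a comparison of two explicit constants. Put
\begin{equation}\label{A}
\cA=e^{s(s+2)/(s+1)}\,|m-1|^{1/2}\,|m|^{-1/(s+1)}.
\end{equation}
If $m=-1$ or $m=-2$, put $\cB=2^{9/2}$. For all other $m$, define $y>1$ and $\cB$ by
\begin{equation}\label{B}
\frac{y^{s+1}}{(s+1)y-s}=|m|,\qquad
\cB=\frac{(s+1)^{s+1}}{s^s}\cdot\frac{(y-1)\bigl((s+1)y-s\bigr)}{y}.
\end{equation}
The first fraction increases from $1$ to $\infty$ on $[1,\infty)$, so $y$ is well defined. We show that \eqref{measure} holds whenever $\cB>\cA$. For the numbers $1$, $\log2$, $\pi^2$ this condition reads $2^{9/2}>\sqrt2\,e^{8/3}$, that is, $8>e^2$.

\subsection{} Several earlier works use determinants for similar purposes.
\begin{itemize}
\item Zudilin \cite{Z} gave an irrationality criterion based on Hankel determinants and Heine's formula.
\item Fauzan \cite{F} proved that $\zeta(5)$ is irrational. He uses Hankel determinants of a rational weight with many poles, and estimates them both prime by prime and through logarithmic energy. We follow this general scheme in \S\S\ref{s:arith}--\ref{s:size}.
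\item Lai \cite{L} used determinants of this type to prove the linear independence of $1,\zeta(3),\zeta(4)$; see also \cite{Le}, and \cite{FLSZ} for odd zeta values. The grouping of poles by residue classes and the use of rank restrictions in \S\ref{s:arith} are ideas from \cite{F}, \cite{L}.
\end{itemize}
A different method gave the linear independence of $1,\zeta(2),L(2,\chi_{-3})$ in \cite{CDT}. No theorem from these papers is needed below.

\subsection{} In a linear independence problem the weight depends on the unknown coefficients $c_j$ and has no definite sign, so its Hankel determinants may vanish. In \cite{L} this difficulty is handled with an auxiliary prime. We use instead the main observation of \cite[\S3]{BB}: if a discrete weight satisfies a first order difference equation with rational coefficients, and $Y(\ze)$ solves the associated discrete Riemann--Hilbert problem (DRHP), then
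\[
M(\ze)=Y(\ze-1)D(\ze)Y(\ze)^{-1}
\]
is a polynomial for an explicit matrix $D(\ze)$, and its degree does not depend on the number of particles.

In \cite{BB} this leads to recurrences for gap probabilities. Here the bound on the degree shows that $s+1$ consecutive Hankel determinants cannot all vanish. It plays the role of Shidlovsky's lemma in the theory of $E$-functions. The conclusion is uniform in the $c_j$, which is what gives the measure \eqref{measure}. The setting of \cite{BB} needs two modifications: the difference equation is inhomogeneous, so that $D(\ze)$ is triangular, and the normalization at infinity involves a divergent series.

The determinants and the DRHP are defined in \S\ref{s:DRHP}. The Lax equation and the non-vanishing theorem are proved in \S\ref{s:Lax}. A lower bound for a nonzero determinant is obtained in \S\ref{s:arith}. In \S\ref{s:eq} we solve two equilibrium problems, which give an upper bound in \S\ref{s:size}. The two bounds are compared in \S\ref{s:appl}.

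\subsection{} Throughout the paper, $m\ne0,1$ and $s\ge1$ are fixed, and $c_0,\dots,c_s$ are integers with $H\ge1$. We write
\[
\rho(x)=\sum_{j=1}^s\frac{c_j}{x^j},\qquad
\eps=c_0+\sum_{j=1}^sc_j\Li_j(1/m)=c_0+\sum_{t\ge1}m^{-t}\rho(t).
\]
All estimates $O(\cdot)$ and $o(\cdot)$ in the size of a determinant are uniform in $c_0,\dots,c_s$. The $p$-adic valuation is denoted by $v_p$. For a Laurent series $f$ in $1/x$, we denote by $[x^{-1}]f$ its coefficient of $x^{-1}$ and by $(f)_+$ its polynomial part. Rational functions are expanded at infinity when these symbols are applied to them. We will often use the identity
\begin{equation}\label{resrho}
\Res{x=t}\frac{\rho(x-t)}{k-x}=\rho(k-t),\qquad k\ne t.
\end{equation}

\section{Hankel determinants and a discrete Riemann--Hilbert problem}\label{s:DRHP}

\subsection{} We begin by attaching a linear functional to the integers $c_j$.

\begin{lem}\label{l:L}
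There is a unique linear functional $L:\bQ[x]\to\bQ$ such that
\begin{equation}\label{shift}
L\bigl(f(x)\bigr)-mL\bigl(f(x+1)\bigr)=-\Res{x=0}f(x)\rho(x).
\end{equation}
It remains unique if values in an extension of $\bQ$ are allowed. The formal series $S(\ze)=\sum_{j\ge0}L(x^j)\ze^{-j-1}$ has coefficients in $\bZ[1/(m-1)]$, satisfies
\begin{equation}\label{Sdiff}
mS(\ze-1)-S(\ze)=\rho(\ze),
\end{equation}
and is not the expansion of a rational function.
\end{lem}

\begin{proof}
Set $c_j=0$ for $j>s$. Each of \eqref{shift} and \eqref{Sdiff} is equivalent to the recurrence
\[
(m-1)L(x^j)=c_{j+1}-m\sum_{i<j}\binom ji L(x^i),\qquad j\ge0.
\]
This proves everything except the last claim. Suppose that $S$ is rational. As $\rho$ has a pole at $0$, \eqref{Sdiff} shows that $S$ has a pole in $\bZ$. If $k_-$ and $k_+$ are the least and the greatest such poles, then the left side of \eqref{Sdiff} has poles at both $k_-$ and $k_++1$. But $\rho$ has only one pole.
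\end{proof}

Define rational numbers $S_k$ by the same difference equation:
\begin{equation}\label{Sk}
S_0=-c_0,\qquad mS_{k-1}-S_k=\rho(k)\quad(k\ge1).
\end{equation}
Explicitly,
\begin{equation}\label{Skexpl}
S_k=-c_0m^k-\sum_{t=0}^{k-1}m^t\rho(k-t)=\sum_{t\ge1}m^{-t}\rho(k+t)-\eps m^k.
\end{equation}
We extend $L$ to rational functions whose poles are simple and lie in $\bZ_{\ge0}$ by setting $L(1/(k-x))=S_k$. Equivalently,
\begin{equation}\label{L}
L(f)=[x^{-1}]\bigl(f(x)S(x)\bigr)-\sum_{k\ge0}S_k\Res{x=k}f(x).
\end{equation}
For a natural number $K$, put
\[
Q(x)=x(x-1)\dotsm(x-K+1),\qquad
\Delta_n=\det\bigl[L(x^{i+j}/Q)\bigr]_{i,j=0}^{n-1},\qquad \Delta_0=1.
\]
Thus $\Delta_n$ is a rational number which depends on $K$ and on the $c_j$. It does not change if the monomials $x^i$ and $x^j$ are replaced by any monic polynomials $f_i$ and $g_j$ of the same degrees.

\subsection{} Let $\om(k)=-S_k/Q'(k)$ for $0\le k<K$, and $\om(k)=0$ for all other integers $k$. Put
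\[
N=\matr0100,\qquad \Psi(\ze)=\matr{1}{S(\ze)/Q(\ze)}{0}{1}.
\]
If $\Delta_n\ne0$, there is a unique monic polynomial $P$ of degree $n$ such that $L(x^jP/Q)=0$ for $0\le j<n$.

\begin{prop}[Solution of the DRHP]\label{p:DRHP}
Assume that $\Delta_n\ne0$. There is a $2\times2$ matrix $Y(\ze)$ of rational functions, with no poles outside $\{0,\dots,K-1\}$, such that
\begin{enumerate}[(a)]
\item $Y(\ze)\bigl(I-\om(k)N/(\ze-k)\bigr)$ is regular at $\ze=k$ for every $k\in\bZ$;
\item $Y(\ze)\Psi(\ze)=\bigl(I+O(\ze^{-1})\bigr)\operatorname{diag}(\ze^n,\ze^{-n})$ as formal series;
\item $\det Y(\ze)\equiv1$;
\item the first row of $Y\Psi$ is $(P,h)$, where $h(\ze)=\sum_{j\ge n}L(x^jP/Q)\,\ze^{-j-1}$.
\end{enumerate}
\end{prop}

\begin{rem}
Property (a) is the residue condition of \cite[\S2]{BB} for the weight $\om$. The factor $\Psi$ in (b) accounts for the first term in \eqref{L}.
\end{rem}

\begin{proof}
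For any polynomial $R$, let
\[
\widetilde R(\ze)=\sum_{k=0}^{K-1}\frac{R(k)\om(k)}{\ze-k}-\Bigl(\frac{RS}{Q}\Bigr)_+(\ze).
\]
By \eqref{L}, we have $RS/Q+\widetilde R=\sum_{j\ge0}L(x^jR/Q)\ze^{-j-1}$. Take $(P,\widetilde P)$ as the first row of $Y$. If $n=0$, take $(0,1)$ as the second row. If $n\ge1$, take $(R,\widetilde R)$, where $R$ is the polynomial of degree less than $n$ with $L(x^jR/Q)=\delta_{j,n-1}$ for $0\le j<n$. It exists because $\Delta_n\ne0$. Then (a), (b) and (d) hold by construction. By (a), $\det Y$ has no poles, and by (b) it tends to $1$ at infinity. This gives (c).
\end{proof}

\section{The Lax equation and non-vanishing of the determinants}\label{s:Lax}

\subsection{} Put $d_1(\ze)=\ze^{s+1}$ and $d_2(\ze)=m\ze^s(\ze-K)$. Since $\ze Q(\ze-1)=(\ze-K)Q(\ze)$, we have
\begin{equation}\label{d1d2}
\frac{d_2(\ze)}{Q(\ze-1)}=\frac{m\,d_1(\ze)}{Q(\ze)}.
\end{equation}

\begin{thm}[Lax equation]\label{t:Lax}
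In the situation of Proposition \ref{p:DRHP}, let
\[
D(\ze)=\matr{d_1(\ze)}{d_1(\ze)\rho(\ze)/Q(\ze)}{0}{d_2(\ze)},\qquad
M(\ze)=Y(\ze-1)D(\ze)Y(\ze)^{-1}.
\]
Then $M(\ze)$ is a polynomial of degree $s+1$, and
\begin{equation}\label{M12}
M_{12}(\ze)=d_2(\ze)h(\ze-1)P(\ze)-d_1(\ze)P(\ze-1)h(\ze).
\end{equation}
\end{thm}

\begin{proof}
The matrix $M$ is rational, and its only possible poles are $k=0,\dots,K$. By parts (a) and (c) of Proposition \ref{p:DRHP}, it is regular at $k$ provided that
\[
\Bigl(I+\frac{\om(k-1)N}{\ze-k}\Bigr)D(\ze)\Bigl(I-\frac{\om(k)N}{\ze-k}\Bigr)
\]
is regular there. This product is upper triangular with diagonal entries $d_1,d_2$, and its remaining entry is
\[
\frac{d_1(\ze)\rho(\ze)}{Q(\ze)}+\frac{\om(k-1)d_2(\ze)-\om(k)d_1(\ze)}{\ze-k}.
\]
For $k=0$ both terms are regular, because $d_1=\ze^{s+1}$ and $\om(-1)=0$. For $k=K$ they are regular because $d_2(K)=\om(K)=0$. For $0<k<K$, taking residues in \eqref{d1d2} gives $d_2(k)/Q'(k-1)=md_1(k)/Q'(k)$. Hence the residue of our entry equals
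\[
\frac{d_1(k)}{Q'(k)}\bigl(\rho(k)-mS_{k-1}+S_k\bigr),
\]
which is zero by \eqref{Sk}. So $M$ is a polynomial.

By \eqref{Sdiff} and \eqref{d1d2}, $D(\ze)\Psi(\ze)=\Psi(\ze-1)\operatorname{diag}(d_1,d_2)$. Therefore
\[
M(\ze)=(Y\Psi)(\ze-1)\cdot\operatorname{diag}\bigl(d_1(\ze),d_2(\ze)\bigr)\cdot(Y\Psi)(\ze)^{-1}.
\]
The degree of $M$ and formula \eqref{M12} now follow from parts (b)--(d) of Proposition \ref{p:DRHP}.
\end{proof}

\subsection{} We can now prove the result for which the DRHP was introduced.

\begin{thm}[Non-vanishing]\label{t:nonzero}
For every $K\ge1$, at least one of the determinants $\Delta_K,\Delta_{K+1},\dots,\Delta_{K+s}$ is nonzero.
\end{thm}

\begin{proof}
As $\Delta_0=1$, it is enough to show that $\Delta_n\ne0$ implies $\Delta_{n+l+1}\ne0$ for some $l$ with $0\le l\le s$.

The series $h=PS/Q+\widetilde P$ is not zero, because $S$ is not rational. Write $h=\gamma\ze^{-n-l-1}+\dotsb$ with $\gamma\ne0$ and $l\ge0$. By \eqref{M12}, the leading term of $M_{12}$ is $(m-1)\gamma\ze^{s-l}$. Since $M_{12}$ is a polynomial, $l\le s$.

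By the definition of $l$, the value $L(x^jP/Q)$ is $0$ for $j<n+l$ and $\gamma$ for $j=n+l$. Compute $\Delta_{n+l+1}$ in the basis $1,\dots,x^{n-1},P,xP,\dots,x^lP$. The matrix is block diagonal, and its first block has determinant $\Delta_n$. The second block has zeros above the antidiagonal and $\gamma$ on it. Hence $\Delta_{n+l+1}=\pm\gamma^{l+1}\Delta_n\ne0$.
\end{proof}

\noindent{\sc Convention.} In the rest of the paper $K\le n\le K+s$, and $K$ is large in terms of $m$ and $s$.

\section{Denominators of the determinants}\label{s:arith}

\subsection{} The goal of this section is

\begin{thm}[Lower bound]\label{t:lower}
If $\Delta_n\ne0$, then $\log|\Delta_n|\ge-\frac12n^2\log\cA-o(n^2)$.
\end{thm}

The proof rests on three estimates for $v_p(\Delta_n)$. For the first two we use the monic polynomials $f_i=\prod_{k=0}^{i-1}(x-k)$ and $g_j=\prod_{k=K-j}^{K-1}(x-k)$. Thus $\Delta_n=\det[L(\phi_{ij})]$, where $\phi_{ij}=f_ig_j/Q$. Writing $r=r_{ij}=i+j-K$, we have
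\begin{equation}\label{phi}
\phi_{ij}=\begin{cases}
\displaystyle r!\binom{x-K+j}{r},& r\ge0,\\[3mm]
\displaystyle\prod_{k=0}^{l}\frac1{x-i-k}=\frac1{l!}\sum_{k=0}^l\binom lk\frac{(-1)^{l-k}}{x-i-k},& r=-l-1<0.
\end{cases}
\end{equation}
In the second case all the poles lie in $\{0,\dots,K-1\}$. For every permutation $\sigma$ of $\{0,\dots,n-1\}$,
\begin{equation}\label{perm}
\sum_i(r_{i\sigma(i)}+1)=n(n-K)\ge0,\qquad
\sum_i\max(r_{i\sigma(i)}+1,0)\le\frac{(2n-K)^2}{4}.
\end{equation}
The second inequality holds because any $k$ of the numbers $r_{i\sigma(i)}+1$ have sum at most $k(2n-K-k)$.

Let $d=\operatorname{lcm}(1,\dots,2n)$. If $f$ is an integer-valued polynomial of degree at most $2n$, then its $j$th Taylor coefficient at any integer lies in $d^{-j}\bZ$. Indeed, by translation it suffices to check this at $0$, and $f$ is an integer combination of $1$ and the polynomials $\binom xi=\frac xi\prod_{k=1}^{i-1}(\frac xk-1)$.

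\begin{lem}[All primes]\label{l:all}
For every prime $p$,
\[
v_p(\Delta_n)\ge-sn\lfloor\log_p2n\rfloor-\tfrac14(2n-K)^2\,v_p(m-1).
\]
\end{lem}

\begin{proof}
Rewrite \eqref{shift} as
\[
(m-1)L(f)=\Res{x=0}f\rho-mL\bigl(f(x+1)-f(x)\bigr).
\]
By induction, $L(f)\in(m-1)^{-r-1}d^{1-s}\bZ$ for every integer-valued polynomial $f$ of degree $r\le2n$. Also, $S_k\in d^{-s}\bZ$ for $k<K$, by \eqref{Skexpl}. We apply this to \eqref{phi}, using Legendre's formula for the valuation of a factorial and the identity $-\lfloor l/q\rfloor=\lfloor(-l-1)/q\rfloor+1$. In both cases of \eqref{phi} we get
\[
v_p\bigl(L(\phi_{ij})\bigr)\ge\sum_q\bigl(\lfloor r/q\rfloor+1-s\bigr)-\max(r+1,0)\,v_p(m-1),
\]
where $q$ runs over the powers $p,p^2,\dots$ not exceeding $2n$. Since $\lfloor r/q\rfloor+1\ge(r+1)/q$, the claim follows by expanding the determinant and using \eqref{perm}.
\end{proof}

\subsection{} The primes dividing $m$ contribute to the numerator of $\Delta_n$.

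\begin{lem}[Primes dividing $m$]\label{l:m}
If $p\mid m$, then
\[
v_p(\Delta_n)\ge\frac{n^2\,v_p(m)}{2(s+1)}-O(n\log n).
\]
\end{lem}

\begin{proof}
Let $X=-c_0+\sum_{j\ge1}m^j\rho(-j)\in\bQ_p$. The series converges, and $v_p(X)$ is bounded below independently of the $c_j$. We claim that in $\bQ_p$
\begin{equation}\label{padic}
L(f)=-\sum_{t\ge0}m^t\Res{x=t}f(x)\bigl(\rho(x-t)+X\bigr).
\end{equation}
On polynomials the right side satisfies \eqref{shift}, so it agrees with $L$. For $f=1/(k-x)$ it equals $m^kX-\sum_{t\ne k}m^t\rho(k-t)$ by \eqref{resrho}, and this is $S_k$ by \eqref{Skexpl}.

Thus $[L(\phi_{ij})]=-\sum_tm^tB_t$, where $B_t$ is the matrix of the residues at $t$ in \eqref{padic}. The function $(\rho(x-t)+X)/Q(x)$ has a pole of order at most $s+1$ at $t$, so $\operatorname{rank}B_t\le s+1$. From \eqref{phi}, \eqref{resrho} and $v_p(l!)=l/(p-1)+O(\log(l+2))$ we obtain
\[
v_p\bigl((B_t)_{ij}\bigr)\ge\frac{r_{ij}+1}{p-1}-C\log(n+t),\qquad C=C(m,s).
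\]
Expanding by rows gives
\[
\Delta_n=(-1)^n\sum_{t_0,\dots,t_{n-1}\ge0}m^{t_0+\dots+t_{n-1}}\det\bigl[(B_{t_i})_{ij}\bigr].
\]
In a nonzero term no value occurs more than $s+1$ times among the $t_i$. Hence
\[
\sum_it_i\ge\sum_{i<n}\Bigl\lfloor\frac i{s+1}\Bigr\rfloor\ge\frac{n^2}{2(s+1)}-n.
\]
By \eqref{perm} and $\log(n+t)\le\log n+t/n$, the valuation of such a term is at least $(v_p(m)-C/n)\sum t_i-Cn\log n$. The lemma follows.
\end{proof}

\subsection{} For large $p$, only the nodes $k\ge p$ produce denominators.

\begin{lem}[Large primes]\label{l:large}
If $p>K/(s+1)$, then $v_p(\Delta_n)\ge-(s+1)\max(K-p,0)$.
\end{lem}

\begin{proof}
As $K$ is large, $p\nmid m-1$ and $p^2>K$. The numbers $S_0,\dots,S_{p-1}$ are $p$-integral. By Lagrange interpolation there is a polynomial $T$ with $p$-integral coefficients such that $T(k)=S_k$ for $0\le k<p$. The sum of the residues of $fT$ is $[x^{-1}](fT)$, so \eqref{L} gives
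\[
L(x^{i+j}/Q)=A_{ij}+\sum_{p\le k<K}b_k\,k^{i+j},
\]
where
\[
A_{ij}=[x^{-1}]\frac{x^{i+j}(S-T)}{Q},\qquad b_k=\frac{T(k)-S_k}{Q'(k)}.
\]
The matrix $A$ is $p$-integral, because $Q$ is monic. This settles the case $p\ge K$.

Let $p<K$. For $J\subseteq\{p,\dots,K-1\}$, let $V_J$ be the matrix with columns $(1,k,\dots,k^{n-1})^{\mathsf T}$, $k\in J$. Then
\begin{equation}\label{border}
\Delta_n=\sum_J(-1)^{|J|}\prod_{k\in J}b_k\cdot\det\matr{A}{V_J}{V_J^{\mathsf T}}{0}.
\end{equation}
For invertible $A$, this is the expansion of $\det A\cdot\det(I+\operatorname{diag}(b_k)V^{\mathsf T}A^{-1}V)$ in principal minors, where $V=V_{\{p,\dots,K-1\}}$. The general case follows by continuity. Divided differences of the columns of $V_J$ have integer entries. So the determinant in \eqref{border} is a $p$-integral multiple of $\prod(k-k')^2$, the product being taken over the pairs $k<k'$ in $J$.

Consider a residue class modulo $p$ which contains $\ell$ of the nodes $0,\dots,K-1$ and $j$ elements of $J$. Then $j\le\ell-1\le s$. For a node $k$ in this class, $v_p(Q'(k))=\ell-1$ and $v_p(S_k)\ge-s$. Hence the class contributes to the valuation of the $J$th term at least
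\[
j(j-1)-j(\ell-1+s)=(\ell-1-j)(s+1-j)-(s+1)(\ell-1)\ge-(s+1)(\ell-1).
\]
The sum of $\ell-1$ over all classes is $K-p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
We have $\log|\Delta_n|=\sum_pv_p(\Delta_n)\log p$. Use Lemma \ref{l:m} for $p\mid m$, Lemma \ref{l:all} for the other primes $p\le K/(s+1)$, and Lemma \ref{l:large} for the rest. By the prime number theorem,
\begin{gather*}
sn\sum_{p\le K/(s+1)}\lfloor\log_p2n\rfloor\log p=\frac{s\,n^2}{s+1}+o(n^2),\\
(s+1)\sum_{K/(s+1)<p\le K}(K-p)\log p=\frac{s^2n^2}{2(s+1)}+o(n^2).
\end{gather*}
Therefore
\[
\frac{\log|\Delta_n|}{n^2}\ge\frac{\log|m|}{2(s+1)}-\frac{\log|m-1|}{4}-\frac{s(s+2)}{2(s+1)}-o(1)=-\frac12\log\cA-o(1).\qedhere
\]
\end{proof}

\section{Equilibrium measures}\label{s:eq}

\subsection{} From now on we distinguish the \emph{line case} $m\in\{-1,-2\}$ and the \emph{lattice case}, which covers all other $m$. Let $\lambda=\log|m|$, and for $\tau\in\bR$ put
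\[
V(\tau)=\begin{cases}
\pi|\tau|+\int_0^1\log|i\tau+v|\,dv&\text{in the line case},\\[1mm]
\lambda\tau+\int_0^1\log|\tau+v|\,dv&\text{in the lattice case}.
\end{cases}
\]
For a real measure $\mu$ on $\bR$ we write $U(z)=\int\log|z-\tau|\,d\mu(\tau)$.

\begin{prop}[Equilibrium measures]\label{p:eq}
There exist a constant $F$ and a compactly supported real measure $\mu$ of total mass $1$, with a density in $L^2(\bR)$, such that $\Phi=2U-V-F$ has the following properties.
\begin{enumerate}[(a)]
\item In the line case, $\Phi\le0$ on $\bR$, and $\Phi=0$ on the support of $\mu$.
\item In the lattice case, there are $0<a<b$ such that $\mu$ is supported in $[0,b]$ and has density $s$ on $(0,a)$. The function $\Phi$ is non-increasing on $[0,\infty)$ and vanishes on $[a,b]$.
\item In both cases, $\int(U-V)\,d\mu=-\frac12\log\cB$.
\end{enumerate}
\end{prop}

\begin{rem}
Part (b) describes an equilibrium problem with an upper bound on the density, as in \cite{R}. The construction for (a) is the superposition of arcsine laws from \cite{BR}. Positivity of $\mu$ will not be needed.
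\end{rem}

We first reduce (c) to the computation of two numbers, assuming (a) or (b). Let $z_0=i$ in the line case and $z_0=-1$ in the lattice case. Direct integration gives $V(\tau)=\tau V'(\tau)-1+\log|\tau-z_0|$. As $U'$ is the principal value of the Cauchy transform of $\mu$, symmetrization gives $\int2\tau U'\,d\mu=1$. Next, $\int\tau\Phi'\,d\mu=-\int\Phi\,d\mu$. Indeed, in the line case both sides vanish, and in the lattice case we integrate by parts on $(0,a)$. These three identities yield $\int V\,d\mu=\int\Phi\,d\mu+U(z_0)$, and so
\begin{equation}\label{virial}
2\int(U-V)\,d\mu=F-U(z_0).
\end{equation}

\subsection{The line case} The arcsine law on $[-\xi,\xi]$ has potential $\log|(z+\sqrt{z^2-\xi^2})/2|$, where the root is asymptotic to $z$. Put
\[
R=\sqrt{1+\xi^2},\qquad \chi(\xi)=\tfrac12(1+3\xi-R).
\]
The function $\chi$ is increasing on $[0,\infty)$, with $\chi(0)=0$ and $\chi(3/4)=1$. Let $\mu$ be the mixture of the arcsine laws over $0<\xi\le3/4$ with weight $d\chi(\xi)$. Its density is $O(1+|\log|\tau||)$. For $\tau>0$,
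\[
2U'(\tau)=\int_0^{\min(\tau,3/4)}\frac{2\,d\chi(\xi)}{\sqrt{\tau^2-\xi^2}}
\le\int_0^\tau\frac{(3-\xi/R)\,d\xi}{\sqrt{\tau^2-\xi^2}}=\frac{3\pi}2-\arctan\tau=V'(\tau),
\]
with equality for $\tau\le3/4$. Since $U$ and $V$ are even, (a) holds with $F=2U(0)-V(0)=2U(0)+1$.

One checks by differentiation that
\[
\int_0^\xi\chi\,\frac{d\xi}\xi=\chi+\frac12\log\frac{1+R}2,\qquad
\int_0^\xi\chi\,\frac{dR}{1+R}=\chi-\frac32\log(\xi+R)+\log\frac{1+R}2.
\]
Integrating by parts, and using $R=5/4$ at $\xi=3/4$, we find
\[
U(0)=\int_0^{3/4}\log\frac\xi2\,d\chi=-1-\frac32\log2,\qquad
U(i)=\int_0^{3/4}\log\frac{1+R}2\,d\chi=-1+\frac32\log2.
\]
Thus $F-U(i)=-\frac92\log2$, and (c) follows from \eqref{virial}.

\subsection{The lattice case} With $y$ as in \eqref{B}, put $\al=\sqrt y$ and $\be=(s+1)\al-s/\al$. Then $\be>\al>1$ and $\lambda=(2s+1)\log\al-\log\be$. Define $\theta>0$ by
\begin{equation}\label{theta}
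\frac1\theta=\be+\frac1\be-\al-\frac1\al=s\al-\frac{s+1}\al+\frac1\be=\frac{s(s+1)(y-1)^2}{\al^2\be}.
\end{equation}
The function $z(u)=\theta(\al+\al^{-1}-u-u^{-1})$ maps the punctured disc $0<|u|<1$ conformally onto $\bC\setminus[a,b]$, where $a=z(1)>0$ and $b=z(-1)$. It preserves the sign of the imaginary part, and
\begin{equation}\label{factor}
z=-\theta\,\frac{(1-\al u)(\al-u)}{\al u},\qquad z+1=-\theta\,\frac{(1-\be u)(\be-u)}{\be u}.
\end{equation}
The intervals $(0,a)$ and $(b,\infty)$ correspond to $u\in(1/\al,1)$ and $u\in(-1,0)$.

Consider, with principal logarithms,
\[
G(z)=s\log(1-\al u)-(s+1)\log(1-u/\al)+\log(1-u/\be).
\]
This function is analytic off $[0,b]$ and has bounded imaginary part. It extends continuously to both sides of the cut, apart from a logarithmic singularity at $0$. By \eqref{theta}, $G(z)=1/z+O(z^{-2})$ at infinity. Cauchy's formula therefore gives $G(z)=\int(z-\tau)^{-1}d\mu(\tau)$, where
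\[
d\mu=-\pi^{-1}\operatorname{Im}G(\tau+i0)\,d\tau
\]
is supported in $[0,b]$ and has mass $1$. Its density is bounded and equals $s$ on $(0,a)$.

Put $G_\al(u)=\log|(1-\al u)/(\al-u)|$, and define $G_\be$ in the same way. By \eqref{factor}, on the real axis
\begin{equation}\label{Phiprime}
\Phi'(\tau)=2\operatorname{Re}G(\tau)-\lambda+\log\Bigl|\frac\tau{\tau+1}\Bigr|=(2s+1)G_\al(u)-G_\be(u).
\end{equation}
This vanishes for $|u|=1$, so we may choose $F$ such that $\Phi=0$ on $[a,b]$. For real $u$, \eqref{factor} also gives
\begin{equation}\label{eta}
(2s+1)\,uG_\al'(u)=\frac{\eta_0}{\tau},\qquad uG_\be'(u)=\frac{\eta_1}{\tau+1},
\end{equation}
where $\eta_0=(2s+1)\theta(\al-1/\al)$ and $\eta_1=\theta(\be-1/\be)>0$. By \eqref{theta}, $\eta_0-\eta_1=1$. So on each of the intervals $(0,a)$ and $(b,\infty)$, the right side of \eqref{Phiprime} increases with $|u|$. As it vanishes at $|u|=1$, it is negative on both intervals. This proves (b).

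For real $\tau\notin(a,b)$ we have
\begin{equation}\label{Phi}
\Phi(\tau)=(2s+1)\tau\,G_\al(u)-(\tau+1)G_\be(u)-\log|u|.
\end{equation}
Indeed, both sides are continuous and vanish at $a$ and $b$, and their derivatives agree by \eqref{Phiprime} and \eqref{eta}. As $\tau\to+\infty$, the left side is $-\lambda\tau+\log\tau-F+o(1)$. The right side is
\[
\tau\Phi'(\tau)-G_\be(u)-\log|u|=-\lambda\tau+1+\log\be+\log(\tau/\theta)+o(1).
\]
Hence $F=-1+\log(\theta/\be)$. At $\tau=-1$ we have $u=1/\be$ and $V(-1)=-\lambda-1$. Since $(\al\be-1)/(\be-\al)=(s+1)\al/s$, formula \eqref{Phi} gives
\[
2U(-1)+\lambda+1-F=(2s+1)\log\frac{(s+1)\al}{s}+\log\be.
\]
Combining these values with the last expression in \eqref{theta}, we obtain
\[
2\bigl(F-U(-1)\bigr)=\log\frac\theta{\be^3}-(2s+1)\log\frac{s+1}s
=-2\log\Bigl(\frac{(s+1)^{s+1}}{s^s}\cdot\frac{(y-1)\be}{\al}\Bigr).
\]
The right side is $-2\log\cB$. By \eqref{virial}, this proves (c) and completes the proof of Proposition \ref{p:eq}. \qed

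\section{Size of the determinants}\label{s:size}

\subsection{} In this section we prove

\begin{thm}[Upper bound]\label{t:upper}
There is a constant $C_0=C_0(m,s)>0$ such that, if $|\eps|\le e^{-C_0n}$, then
\[
|\Delta_n|\le H^n\exp\bigl(-\tfrac12n^2\log\cB+o(n^2)\bigr).
\]
\end{thm}

We first write $L$ as an integral of a function $W$ over a contour $\Gamma$. In the lattice case, let $\Gamma$ be the union of the positively oriented circles $\Gamma_t=\{|x+t|=1/4\}$, $t=1,2,\dotsc$, and let $W(x)=m^{-t}\rho(x+t)$ on $\Gamma_t$. In the line case, let $\Gamma$ be the line $\operatorname{Re}x=-1/2$ oriented upward, and let
\[
W(x)=\sum_{j=1}^s\frac{c_j}{(j-1)!}\Bigl(-\frac d{dx}\Bigr)^{j-1}\frac{\pi|m|^x}{\sin\pi x}.
\]
In the latter case $W(x+1)=mW(x)$, the principal part of $W$ at $0$ is $\rho$, and $W(x)=O(He^{-\pi|\operatorname{Im}x|})$ on $\Gamma$.

\begin{lem}\label{l:int}
For every polynomial $f$ we have $L(f/Q)=\int f\,d\nu$. Here $\nu$ is the sum of the measure $W(x)\,dx/(2\pi iQ(x))$ on $\Gamma$ and of the point masses $\eps m^k/Q'(k)$ at $k=0,\dots,K-1$.
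\end{lem}

\begin{proof}
Let $L^*(f)=(2\pi i)^{-1}\int_\Gamma fW\,dx$. On polynomials $L^*$ satisfies \eqref{shift}, and therefore agrees with $L$. In the lattice case this is seen by shifting the index $t$, and in the line case by moving $\Gamma$ one unit to the right.

Next, $L^*(1/(k-x))=\sum_{t\ge1}m^{-t}\rho(k+t)$. In the lattice case this is immediate from \eqref{resrho}. In the line case we move $\Gamma$ to the left by an integer $T$, collect the residues by \eqref{resrho}, and note that the remaining integral tends to $0$ as $T\to\infty$. By \eqref{Skexpl}, it follows that $L(f)=L^*(f)+\eps\sum_km^k\operatorname{Res}_{x=k}f$ on the whole domain of $L$.
\end{proof}

\subsection{} Let $\mu$, $U$, $F$, $\Phi$ be as in Proposition \ref{p:eq}, and let $E=\int U\,d\mu$. The next estimate is standard, and we include the short proof.

\begin{lem}\label{l:vand}
Uniformly in $z_1,\dots,z_n\in\bC$,
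\[
\sum_{i\ne j}\log|z_i-z_j|\le2n\sum_iU(z_i)-n^2E+O(n\log n).
\]
\end{lem}

\begin{proof}
By scaling, $\int_\bR\log^2|(z-\tau)/(z'-\tau)|\,d\tau=O(|z-z'|)$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{holder}
U(z)-U(z')=O(|z-z'|^{1/2}),\qquad z,z'\in\bC.
\end{equation}
Let $\sigma_i$ be the uniform probability measure on the circle of radius $n^{-2}$ about $z_i$, and let $\sigma=\sum\sigma_i-n\mu$. A compactly supported signed measure of mass zero, whose positive and negative parts have finite energy, satisfies $\iint\log|z-z'|\,d\sigma(z)\,d\sigma(z')\le0$; see \cite[Lemma I.1.8]{ST}. Expand this inequality. The term with $\sigma_i\otimes\sigma_j$ equals $-2\log n$ if $i=j$, and by subharmonicity it is at least $\log|z_i-z_j|$ if $i\ne j$. Finally, $\int U\,d\sigma_i=U(z_i)+O(1/n)$ by \eqref{holder}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
By Lemma \ref{l:int} and Heine's formula,
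\[
\Delta_n=\frac1{n!}\int\prod_{i<j}(x_i-x_j)^2\prod_{i=1}^nd\nu(x_i).
\]
In the lattice case we may restrict the integral to the set $\Omega$ of configurations with at most $s$ variables on each circle. Indeed, integrating $s+1$ variables over the same $\Gamma_t$ produces a combination of Taylor coefficients at $(-t,\dots,-t)$ of total order at most $(s+1)(s-1)$, whereas the integrand vanishes there to order at least $(s+1)s$. In the line case, let $\Omega$ be the whole domain of integration.

Put $z=-x/n$ in the lattice case and $z=x/(in)$ in the line case. By Lemma \ref{l:vand},
\begin{equation}\label{heine}
|\Delta_n|\le e^{-n^2E+o(n^2)}\int_\Omega\prod_{i=1}^nn^ne^{2nU(z_i)}\,|d\nu(x_i)|.
\end{equation}
We estimate a single factor. Since $|Q'(k)|=k!\,(K-1-k)!\ge2^{1-K}(K-1)!$, the point masses contribute at most $|\eps|e^{O(n)}$ to it. We choose $C_0$ so large that this is at most $e^{nF}$.

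For $x\in\Gamma$, put $\tau=t/n$ if $x\in\Gamma_t$, and $\tau=\operatorname{Im}x/n$ in the line case. Then $|z-\tau|\le1/n$. Let $w=n\tau$ in the lattice case and $w=in\tau$ in the line case. In both cases $|w+v|$ increases with $v\ge0$, and $|Q(x)|\ge\frac12\prod_{k=1}^{K-2}|w+k|$. Hence
\[
\exp\int_0^n\log|w+v|\,dv\le\prod_{k=1}^n|w+k|\le2(n+|w|)^{s+2}\,|Q(x)|.
\]
Together with \eqref{holder} and the size of $W$, this gives, uniformly on $\Gamma$,
\[
n^ne^{2nU(z)}|d\nu(x)|\le He^{nF+o(n)}(1+|\tau|)^{s+2}e^{n\Phi(\tau)}\,|dx|.
\]

Let $\Phi^+$ and $\Phi^-$ be the positive and negative parts of $\Phi$. In the lattice case, Proposition \ref{p:eq}(b) shows that on $\Omega$
\[
\sum_{i:\,x_i\in\Gamma}\Phi^+(\tau_i)\le s\sum_{t\ge1}\Phi^+(t/n)\le sn\int_0^a\Phi\,d\tau=n\int\Phi\,d\mu.
\]
In the line case the first and the last expressions are both zero. Furthermore, $\Phi^-$ grows linearly as $x\to\infty$ along $\Gamma$, so that $\int_\Gamma(1+|\tau|)^{s+2}e^{-n\Phi^-(\tau)}|dx|=O(n)$. Substituting these bounds into \eqref{heine}, we get
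\[
|\Delta_n|\le H^n\exp\Bigl(n^2\Bigl(F+\int\Phi\,d\mu-E\Bigr)+o(n^2)\Bigr).
\]
The coefficient of $n^2$ is $\int(U-V)\,d\mu$, which equals $-\frac12\log\cB$ by Proposition \ref{p:eq}(c).
\end{proof}

\section{Applications: the dilogarithm and the trilogarithm}\label{s:appl}

\subsection{The criterion} We now combine the results of \S\ref{s:Lax}, \S\ref{s:arith} and \S\ref{s:size}.

\begin{thm}\label{t:crit}
Let $m\ne0,1$ and $s\ge1$. If $\cB>\cA$, then \eqref{measure} holds for some $\kappa=\kappa(m,s)$. In particular, the numbers \eqref{list} are linearly independent over $\bQ$.
\end{thm}

\begin{proof}
Let $\delta=\frac14\log(\cB/\cA)>0$. By Theorems \ref{t:lower} and \ref{t:upper}, there is $K_0=K_0(m,s)$ with the following property: if $K\ge K_0$, $K\le n\le K+s$, $\Delta_n\ne0$ and $|\eps|\le e^{-C_0n}$, then $\delta n\le\log H$.

Take $K=\max(K_0,\lfloor\delta^{-1}\log H\rfloor+1)$. By Theorem \ref{t:nonzero}, there is $n$ with $K\le n\le K+s$ and $\Delta_n\ne0$. Since $\delta n>\log H$, we conclude that
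\[
|\eps|>e^{-C_0(K+s)}\ge e^{-C_0(K_0+s+1)}H^{-C_0/\delta}.
\]
This is at least $(2H)^{-\kappa}$ if $\kappa$ is large enough in terms of $m$ and $s$.
\end{proof}

It remains to check that $\cB>\cA$ in the cases of Theorem \ref{t:main}. Write
\[
\cA=e^{s(s+2)/(s+1)}\,|1-1/m|^{1/2}\,|m|^{(s-1)/(2s+2)}.
\]
In the lattice case, we regard $\varphi(y)=\cB\,|m|^{-(s-1)/(2s+2)}$ as a function of a real variable $y>1$ by means of \eqref{B}. With $w=(s+1)y-s$, we have
\[
\frac{\varphi'(y)}{\varphi(y)}=\Bigl(\frac1{y-1}-\frac{s-1}{2y}\Bigr)+\Bigl(\frac{s+1}w-\frac1y\Bigr)+\frac{s-1}{2w}.
\]
Both brackets are positive for $s\le3$, so $\varphi$ is increasing.

\subsection{The dilogarithm} Let $s=2$, and note that $e^{8/3}<14.4$. Three values of $m$ are checked separately; for $m=2$ we have $y=2$.
\[
\begin{array}{c|c|c}
m&\cA&\cB\\ \hline
-1&2^{1/2}e^{8/3}<20.4&2^{9/2}>22.6\\
-2&3^{1/2}\,2^{-1/3}e^{8/3}<19.9&2^{9/2}>22.6\\
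2&2^{-1/3}e^{8/3}<11.5&27/2
\end{array}
\]
The value $y=5/2$ corresponds to $|m|=125/44<3$ and $\cB=891/40$. So for all $|m|\ge3$,
\[
\varphi(y)\ge\frac{891}{40}\Bigl(\frac{44}{125}\Bigr)^{1/6}>18>e^{8/3}\Bigl(\frac43\Bigr)^{1/2}\ge e^{8/3}\,|1-1/m|^{1/2}.
\]
Thus $\cB>\cA$ for every integer $m\ne0,1$.

\subsection{The trilogarithm} Let $s=3$. The value $y=4$ corresponds to $|m|=256/13<20$ and $\cB=832/9$. Since $13^{1/4}>1.898$ and $e^{15/4}<42.53$, for all $|m|\ge20$ we have
\[
\varphi(y)\ge\frac{208}{9}\cdot13^{1/4}>43.8>e^{15/4}\Bigl(\frac{21}{20}\Bigr)^{1/2}\ge e^{15/4}\,|1-1/m|^{1/2}.
\]
Hence $\cB>\cA$, and Theorem \ref{t:main} is proved. \qed

\subsection{Concluding remark} The criterion fails for $s=3$ and $m=-1$, where $\cA>60$. So the linear independence of the four numbers $1$, $\log2$, $\pi^2$, $\zeta(3)$ is not obtained here. Theorem \ref{t:nonzero} holds for all $m\ne0,1$ and all $s$, so the obstacle lies in the size estimates and not in the non-vanishing.

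\end{document}
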